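\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cond}{\mathsf{cond}}
\newcommand{\R}{\mathrm R}

\title[Matroid intersection in arbitrary cardinality]{Nash-Williams' Matroid Intersection Conjecture for ground sets of arbitrary cardinality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nash-Williams conjectured that Edmonds' intersection theorem, in its structural form, holds for any two finitary matroids. Jo\'o proved this for countable ground sets. We prove it in ZFC for ground sets of every cardinality. More generally, each of the two matroids may be the direct sum of a nearly finitary and a nearly cofinitary matroid. It follows that the Packing/Covering Conjecture holds for arbitrary families of finitary and cofinitary matroids.
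\end{abstract}

\maketitle

\section{Introduction}

Matroids may be infinite, in the sense of \cite{BDKPW}. Two matroids $M,N$ on a set $E$ have the \emph{intersection property} if there are a common independent set $I$ and a partition $E=W\sqcup Z$ such that $I\cap W$ spans $W$ in $M$ and $I\cap Z$ spans $Z$ in $N$. We call such an $I$ \emph{optimal}.

A matroid is \emph{finitary} if all its circuits are finite. The \emph{finitarization} $M^{\rm fin}$ is the matroid whose circuits are the finite circuits of $M$. The matroid $M$ is \emph{nearly finitary} if every base of $M^{\rm fin}$ becomes a base of $M$ after deleting finitely many elements. It is \emph{(nearly) cofinitary} if its dual is (nearly) finitary.

Nash-Williams conjectured that any two finitary matroids on a common ground set have the intersection property (see \cite{AZ}). For finite matroids this is Edmonds' theorem \cite{Ed}.

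\subsection*{Previous results}
The intersection property has been established in the following cases, among others.
\begin{enumerate}
\item $M$ and $N$ are partition matroids (Aharoni \cite{Ah}).
\item $M$ is nearly finitary and $N$ is nearly cofinitary (Aigner-Horev, Carmesin and Fr\"ohlich \cite{ACF}).
\item $E$ is countable and each of $M,N$ is nearly finitary or nearly cofinitary (Jo\'o \cite{J1}, extending Aharoni and Ziv \cite{AZ}).
\item $E$ is countable and each of $M,N$ is the direct sum of a finitary and a cofinitary matroid (Jo\'o \cite{J2}).
\end{enumerate}
For finitary matroids of arbitrary size, Jo\'o \cite{J3} showed that the Hall-type condition of Corollary~\ref{cor:hall} below implies that every \emph{finite} set is spanned in $N$ by an $M$-independent set. The extension of the conjecture to all matroids is false, even on a countable ground set, by a recent construction of OpenAI \cite{OAI}. Those examples are neither finitary nor cofinitary.

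Two preprints claim results without a cardinality restriction. The statement in \cite{vdZ} concerns all matroids and is contradicted by \cite{OAI}. Alam \cite{Al} announced a proof, by nonstandard analysis, of intersection and packing/covering for finitary matroids. We have not verified that argument and know of no confirmation of it; the later account in \cite{OAI} records only the countable case. We use neither preprint, and the next theorem is more general than the one announced in \cite{Al}.

\subsection*{New results}
Let $\mathcal C$ be the class of matroids that are the direct sum of a nearly finitary and a nearly cofinitary matroid. Either summand may be empty.

\begin{thm}\label{thm:main}
Any two matroids in $\mathcal C$ on a common ground set, of any cardinality, have the intersection property. In particular, Nash-Williams' conjecture holds for all finitary matroids.
\end{thm}

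This contains (1)--(4), and removes the countability hypothesis from (3) and (4). By \cite{ACF}, the finitary case implies the Aharoni--Berger theorem \cite{AB} for undirected graphs. We do not use that theorem, or any of (1)--(4).

\begin{cor}\label{cor:pc}
Let $(M_i:i\in\Theta)$ be a nonempty family of matroids on a set $E$, each the direct sum of a finitary and a cofinitary matroid. There is a partition $E=E_p\sqcup E_c$ such that the matroids $M_i\res E_p$ have pairwise disjoint spanning sets, and $E_c=\bigcup_i I_i$ with $I_i$ independent in $M_i/E_p$.
\end{cor}

For countable $E$ this is the main theorem of \cite{J2}. The case of finitary $M_i$ answers a question of Bowler and Carmesin \cite{BC}.

\begin{cor}\label{cor:hall}
Let $M,N\in\mathcal C$ be matroids on $E$. Then $N$ has an $M$-independent base if and only if the following holds: whenever $W\subseteq E$ and $M\res W$ has a base independent in $N/(E\sm W)$, the matroid $N/(E\sm W)$ has an $M$-independent base.
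\end{cor}

This removes the countability hypothesis from \cite[Theorem 1.5]{J1}.

\subsection*{Method and credits}
For finitary matroids we prove a reflection statement $\R(\kappa)$ by induction on the regular uncountable cardinal $\kappa$. There are two main new ingredients. Proposition~\ref{prop:aug} is an augmentation theorem valid in every cardinality, and it starts the induction. Proposition~\ref{prop:contract} shows that contracting a small, suitably closed set creates no obstruction, and it drives the induction step.

Waves are due to Aharoni, and for matroids to Aharoni and Ziv \cite{AZ}. Spanning one element at a time while preserving a Hall-type condition is the strategy of \cite{J1}. The induction on cardinals, in which many small obstructions are turned into one wave, is inspired by \cite{ANS,Ah,AB}. At singular cardinals we use the argument of Shelah's singular compactness theorem \cite{Sh,Ho}. Other borrowed arguments are credited where they occur.

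\section{Preliminaries}

Until Section~\ref{sec:ext}, all matroids are finitary unless stated otherwise. We write $\ov X$ for the complement of $X$ in the ground set $E$.

\subsection*{Independence over a set}
A set $A$ \emph{$M$-spans} $X$ if $X\subseteq\cl_M(A)$. It is \emph{$M$-independent over $Y$} if $A\cap Y=\emptyset$ and $A$ is independent in $M/Y$. Equivalently, $A\cap Y=\emptyset$ and no circuit inside $A\cup Y$ meets $A$. In this case $A$ is also independent over every subset of $\cl_M(Y)$. A disjoint union $A\cup A'$ is independent over $Y$ if and only if $A$ is independent over $Y$ and $A'$ is independent over $Y\cup A$.

Let $M_Y$ be the matroid on $E$ obtained from $M/Y$ by adding the elements of $Y$ as loops. Let $r_M(A\mid Y)$ be the rank of $A$ in $M_Y$, a cardinal. If $A$ is finite, then $r_M(A\mid Y)=r_M(A\mid Y_0)$ for some finite $Y_0\subseteq Y$. For finite $A$ and $F$, computing $r(A\cup F\mid Y)$ in two ways gives
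\begin{equation}\label{eq:sym}
r(A\mid Y)-r(A\mid Y\cup F)=r(F\mid Y)-r(F\mid Y\cup A).
\end{equation}

A \emph{$\kappa$-operator} on $E$ is a map $h$ assigning to each finite $F\subseteq E$ a set $h(F)\subseteq E$ of size less than $\kappa$. A set $X$ is \emph{$h$-closed} if $h(F)\subseteq X$ for all finite $F\subseteq X$.

\begin{lem}\label{lem:skew}
Let $T$ be independent over $Y$. For each finite $F$ choose a finite $t(F)\subseteq T$ with $r(F\mid Y\cup t(F))=r(F\mid Y\cup T)$. Then $T\sm t(F)$ is independent over $Y\cup F\cup t(F)$. If $X$ is $t$-closed, then $T\sm X$ is independent over $Y\cup X$.
\end{lem}

\begin{proof}
Apply \eqref{eq:sym} to a finite $A\subseteq T\sm t(F)$, with $Y\cup t(F)$ in place of $Y$. The right side is zero, which gives the first assertion. If $X$ is $t$-closed, it follows that $T\sm X$ is independent over $Y\cup F$ for every finite $F\subseteq X$.
\end{proof}

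\subsection*{Augmenting paths}
Apart from basic matroid theory, the only result we quote is Edmonds' augmenting path lemma. It holds for arbitrary, not necessarily finitary, matroids; see \cite[Section 3]{J1}.

\begin{lem}\label{lem:edmonds}
If a common independent set $I$ of $M$ and $N$ is not optimal, then there is a common independent set $I'$ with $|I'\sm I|=|I\sm I'|+1<\infty$, $\cl_M(I)\subsetneq\cl_M(I')$ and $\cl_N(I)\subsetneq\cl_N(I')$.
\end{lem}

For finite $E$, it follows that every common independent set is $N$-spanned by one of maximum size. It also gives Edmonds' min--max formula, which we use in the form
\begin{equation}\label{eq:minmax}
\min\{r_N(E\mid I): I\text{ is $M$-independent}\}=\max_{W\subseteq E}\bigl(r_N(W\mid\ov W)-r_M(W)\bigr).
\end{equation}

\subsection*{Pairs and waves}
A \emph{pair} is an ordered pair $P=(M,N)$ of matroids on a common set $E$. A \emph{solution} of $P$ is an $M$-independent set that $N$-spans $E$. If one exists, $P$ is \emph{solvable}. We put $P^{\rm op}=(N,M)$ and
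\begin{align*}
P\res X&=(M\res X,N\res X), & P/X&=(M/X,N/X),\\
P[W]&=(M\res W,N/\ov W), & P\ominus W&=(M/W,N\res\ov W).
\end{align*}

A set $W$ is a \emph{wave} of $P$ if some $T\subseteq W$ both $M$-spans $W$ and is $N$-independent over $\ov W$. We call $T$ a \emph{witness}. A witness need not be $M$-independent, but it contains an $M$-independent witness. A \emph{cowave} of $P$ is a wave of $P^{\rm op}$. A pair is \emph{loose} if its only wave is $\emptyset$.

The following facts are immediate from the definitions. The waves of $P[W]$ are the waves of $P$ contained in $W$. For $V\subseteq W$ we have $P[W][V]=P[V]$. The set $\ov W$ is a cowave if and only if $P\ominus W$ is solvable.

\begin{lem}[cf.\ \cite{AZ,J1}]\label{lem:union}
Let $(W_\alpha)$ be a well-ordered family of waves with witnesses $T_\alpha$. Then $\bigcup_\alpha W_\alpha$ is a wave, with witness
\[
T=\bigcup_\alpha\Bigl(T_\alpha\sm\bigcup_{\beta<\alpha}W_\beta\Bigr).
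\]
Hence there is a largest wave $W$, and $P\ominus W$ is loose.
\end{lem}

\begin{proof}
By induction, $T$ $M$-spans each $W_\alpha$. Suppose that an $N$-circuit $C\subseteq T\cup\ov{\bigcup_\alpha W_\alpha}$ meets $T$. For the least $\alpha$ with $C\cap W_\alpha\ne\emptyset$ we have $C\cap W_\alpha\subseteq T_\alpha$. This contradicts the independence of $T_\alpha$ over $\ov{W_\alpha}$.

Finally, if $W'$ is a wave of $P\ominus W$, then the union of witnesses for $W$ and $W'$ shows that $W\cup W'$ is a wave of $P$. So $W'=\emptyset$.
\end{proof}

Let $\kappa$ be an infinite cardinal. A \emph{$\kappa$-wave} of $(M,N)$ is a wave of $(M_S,N)$ for some $S$ with $|S|<\kappa$. Equivalently, $W$ is a $\kappa$-wave if some $T\subseteq W$ is $N$-independent over $\ov W$ and satisfies $r_M(W\mid T)<\kappa$. Finite sets are $\kappa$-waves. A witness in $(M_S,N)$ remains a witness when $S$ grows, so finite unions of $\kappa$-waves are $\kappa$-waves.

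An \emph{obstruction} of $P$ is a nonempty wave $O$ such that $P[O]$ has no nonempty cowave. A pair with no obstruction is \emph{unobstructed}. Loose pairs are unobstructed. If $P$ is unobstructed, then so is every $P[W]$.

\begin{thm}\label{thm:solv}
Every unobstructed pair of finitary matroids is solvable.
\end{thm}

We obtain this by proving the following statement for every regular uncountable cardinal $\kappa$.

\begin{quote}
$\R(\kappa)$: For every unobstructed pair $P$, of any size, and every $\kappa$-operator $g$ on its ground set, there is a $g$-closed set $X$ such that $|X|<\kappa$ and $P\res X$ is solvable.
\end{quote}

\section{Finite augmentation in loose pairs}

A \emph{modification} of an $M$-independent set $B$ is an $M$-independent set $I$ such that $I\sd B$ is finite.

\begin{prop}\label{prop:aug}
Let $P=(M,N)$ be loose, let $B$ be $M$-independent, and let $Y\subseteq E$ be finite. Then some modification of $B$ $N$-spans $B\cup Y$.
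\end{prop}

The case $B=\emptyset$ follows from \cite{J3}, but we need infinite $B$. If the conclusion fails, we build a wave from finite pieces by transfinite recursion. The next lemma supplies the pieces. Its part (c) keeps each piece independent of everything chosen later.

\begin{lem}\label{lem:step}
Let $(M,N)$ be any pair, let $B$ be $M$-independent, and let $X$ be finite. There are a finite set $O$, a base $T$ of $M\res O$, and a set $B'$ such that:
\begin{enumerate}
\item[(a)] $B'$ is $M$-independent over $O$, and $B'\sd B$ is finite;
\item[(b)] $B\subseteq\cl_N(T\cup B')$ and $(B\cup X)\sm O\subseteq\cl_N(B')$;
\item[(c)] if $J$ is $M$-independent over $O$, $J\sd B'$ is finite and $B'\subseteq\cl_N(J)$, then $T$ is $N$-independent over $J$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ be the minimum of $r_N(B\cup X\mid I)$ over all modifications $I$ of $B$. It is finite; let $I_0$ attain it. By Lemma~\ref{lem:skew}, we can add finitely many elements of $B$ to $X\cup(I_0\sd B)$ to obtain a finite set $D$ such that
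\[
C:=B\sm D=I_0\sm D
\]
is $M$-independent over $D$. Consider the finite pair $Q=(M\res D,(N/C)\res D)$.

If $I\subseteq D$ is $M$-independent, then $I\cup C$ is a modification of $B$. Hence
\[
r_N(D\mid I\cup C)\ge r_N(B\cup X\mid I\cup C)\ge k.
\]
Equality holds for $I=I_0\cap D$, since $D\subseteq B\cup X\cup I_0$. By \eqref{eq:minmax}, the maximum of
\[
\delta(W):=r_N(W\mid C\cup(D\sm W))-r_M(W)\qquad(W\subseteq D)
\]
is $k$. Let $O$ be an inclusion-minimal set with $\delta(O)=k$.

Choose a maximum-size common independent set $I$ of $Q$ that spans $B\cap D$ in $N/C$. This is possible because a base of $B\cap D$ in $N/C$ is a common independent set of $Q$. We have
\[
|I|=r_N(D\mid C)-k=r_M(O)+r_N(D\sm O\mid C).
\]
So $T:=I\cap O$ is a base of $M\res O$, and $I\sm O$ spans $D\sm O$ in $N/C$. Put $B'=C\cup(I\sm O)$. Then (a) and (b) hold. Moreover, $\cl_N(B')=\cl_N(C\cup(D\sm O))$, and $T$ is $N$-independent over $B'$.

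Let $J$ be as in (c). Then $J$ $N$-spans $(B\cup X)\sm O$. For every $M$-independent $I'\subseteq O$, the set $I'\cup J$ is a modification of $B$, so
\[
r_N(O\mid I'\cup J)\ge r_N(B\cup X\mid I'\cup J)\ge k.
\]
Applying \eqref{eq:minmax} to $(M\res O,(N/J)\res O)$ gives $W\subseteq O$ with
\[
k\le r_N(W\mid J\cup(O\sm W))-r_M(W)\le\delta(W)\le k.
\]
By minimality $W=O$, and therefore $r_N(O\mid J)=r_N(O\mid B')$. Consequently
\[
r_N(T\mid J)=r_N(O\mid J)-r_N(O\mid J\cup T)\ge r_N(O\mid B')-r_N(O\mid B'\cup T)=|T|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:aug}]
Suppose that no modification of $B$ $N$-spans $B\cup Y$.

\emph{Step 1: a reduction.}
Choose a maximal set $Z$ such that no modification $I$ of $B$ satisfies $B\cup Y\subseteq\cl_N(I\cup Z)$. Zorn's lemma applies because $N$ is finitary and each $(B\cup Y)\sm I$ is finite. Clearly $Z\ne E$.

Every modification $I'\subseteq\ov Z$ of $B\sm Z$ extends to a modification of $B$. Indeed, $I'\cup(B\cap Z)$ becomes independent after deleting finitely many elements, so any base of it containing $I'$ will do. Replace $P,B,Y$ by $P[\ov Z]$, $B\sm Z$, $Y\sm Z$. Then $P$ is still loose, $E\ne\emptyset$, and:
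\begin{enumerate}
\item[(i)] no modification of $B$ $N$-spans $B\cup Y$;
\item[(ii)] for each $f\in E$ there is a modification $I_f$ of $B$ with $B\cup Y\subseteq\cl_N(I_f+f)$.
\end{enumerate}
Here (ii) comes from the maximality of $Z$. We will find an $N$-independent set that $M$-spans $E$. This makes $E$ a wave, a contradiction.

\emph{Step 2: the recursion.}
We construct a continuous increasing sequence of sets $U_\alpha$, and sets $B_\alpha$, such that $B_\alpha$ is $M$-independent over $U_\alpha$ and
\[
\Delta_\alpha:=B_\alpha\sd(B\sm U_\alpha)
\]
is finite. We also ensure that $\Delta_\alpha\subseteq U_{\alpha+1}$. Start with $U_0=\emptyset$ and $B_0=B$.

If $U_\alpha\ne E$, choose a finite nonempty set $F$ with $\Delta_\alpha\subseteq F\subseteq\ov{U_\alpha}$, and put
\[
X=F\cup\bigcup_{f\in F}\bigl(I_f\sm(B\cup U_\alpha)\bigr).
\]
Apply Lemma~\ref{lem:step} to $P\ominus U_\alpha$, $B_\alpha$ and $X$. Call the resulting sets $O_\alpha$, $T_\alpha$ and $B_{\alpha+1}$, and put $U_{\alpha+1}=U_\alpha\cup O_\alpha$. By (a), $B_{\alpha+1}$ is $M$-independent over $U_{\alpha+1}$ and $\Delta_{\alpha+1}$ is finite.

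We claim that $F\subseteq O_\alpha$. Let $f\in F$. The set
\[
K=(I_f\cap U_{\alpha+1})\cup B_{\alpha+1}
\]
is a modification of $B$. Since $(I_f+f)\sm U_\alpha\subseteq B_\alpha\cup X$, part (b) shows that $B_{\alpha+1}$ $N$-spans $(I_f+f)\sm U_{\alpha+1}$. If $f\notin O_\alpha$, then $K$ $N$-spans $I_f+f$, and hence $B\cup Y$, contrary to (i). This proves the claim. In particular, $\Delta_\alpha\subseteq U_{\alpha+1}$ and $U_{\alpha+1}\ne U_\alpha$.

At a limit $\beta$, put $U_\beta=\bigcup_{\alpha<\beta}U_\alpha$ and $B_\beta=B\sm U_\beta$. Since $\Delta_\alpha\subseteq U_\beta$ for $\alpha<\beta$, we have
\begin{equation}\label{eq:limit}
B_\alpha\sm U_\beta=B_\beta\qquad(\alpha<\beta).
\end{equation}
Thus $B_\beta$ is $M$-independent over every earlier $U_\alpha$, and hence over $U_\beta$.

The recursion stops at some $\theta$ with $U_\theta=E$. By induction, $T=\bigcup_{\alpha<\theta}T_\alpha$ $M$-spans every $U_\alpha$. So it $M$-spans $E$.

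\emph{Step 3: $T$ is $N$-independent.}
Call $J$ an \emph{$\alpha$-state} if $J$ is $M$-independent over $U_\alpha$, $J\sd B_\alpha$ is finite, and $B_\alpha\subseteq\cl_N(J)$. States can be extended backwards in two ways.
\begin{itemize}
\item If $J$ is an $(\alpha+1)$-state, then $T_\alpha\cup J$ is an $\alpha$-state, by (a) and (b).
\item If $\beta$ is a limit, $\alpha<\beta$ and $J$ is a $\beta$-state, then $(B_\alpha\cap U_\beta)\cup J$ is an $\alpha$-state, by \eqref{eq:limit}.
\end{itemize}
Induction on $\beta$ now gives the following. If $\alpha\le\beta\le\theta$, $J$ is a $\beta$-state and $A\subseteq\bigcup_{\alpha\le\gamma<\beta}T_\gamma$ is finite, then some $\alpha$-state contains $A\cup J$. At a successor use the first rule. At a limit use the second rule to pass to an earlier stage beyond all the indices occurring in $A$.

Suppose that $C\subseteq T$ is an $N$-circuit, and let $\alpha$ be least with $C\cap T_\alpha\ne\emptyset$. The empty set is a $\theta$-state, so some $(\alpha+1)$-state $J$ contains $C\sm T_\alpha$. By (c), $T_\alpha$ is $N$-independent over $J$. This is a contradiction.
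\end{proof}

\section{The start of the induction}

Call a pair \emph{unhindered} if $T\cup\ov W$ $N$-spans $E$ for every wave $W$ and every witness $T$ of $W$. Loose pairs are unhindered. In an unhindered pair every witness $T$ is $M$-independent. Otherwise some $T-t$ would be a witness, although $t\notin\cl_N((T-t)\cup\ov W)$.

Part (a) of the next lemma is a variant of \cite[Lemma 4.6]{J1}.

\begin{lem}\label{lem:unh}
Let $P=(M,N)$ be unhindered.
\begin{enumerate}
\item[(a)] If $f$ lies in no wave of $P$, then $(M_{\{f\}},N)$ is unhindered.
\item[(b)] If $W_1,W_2$ are waves and $T_1$ is a witness for $W_1$, then $W_1\cap W_2$ is a wave with witness $T_1\cap W_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $T$ witnesses a wave $W$ of $(M_{\{f\}},N)$ and that $\cl_N(T\cup\ov W)\ne E$. Enlarging $W$ and shrinking $T$, we may assume that $f\in W$ and that $T$ is $M$-independent. Then $T$ is a common independent set of $P[W]$, and $r_M(W\mid T)\le1$.

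An augmentation of $T$ as in Lemma~\ref{lem:edmonds} would witness that $W$ is a wave of $P$, which is impossible since $f\in W$. So $T$ is optimal in $P[W]$. That is, $W=V\sqcup Z$, where $T\cap V$ $M$-spans $V$ and $(T\cap Z)\cup\ov W$ $N$-spans $\ov V$. Hence $V$ is a wave of $P$ with witness $T\cap V$. But $(T\cap V)\cup\ov V\subseteq\cl_N(T\cup\ov W)\ne E$, a contradiction.

(b) Let $T_2$ witness $W_2$. By Lemma~\ref{lem:union}, $T=T_2\cup(T_1\sm W_2)$ witnesses $W_1\cup W_2$. So $T$ is $M$-independent, and $T\cup\ov{W_1\cup W_2}$ $N$-spans $E$.

The first fact shows that $T_1\sm W_2$ is $M$-independent over $W_2$. For $x\in(W_1\cap W_2)\sm T_1$, an $M$-circuit through $x$ in $T_1+x$ therefore avoids $T_1\sm W_2$. Thus $T_1\cap W_2$ $M$-spans $W_1\cap W_2$.

For $x\in W_1\sm(W_2\cup T_1)$, the second fact gives an $N$-circuit through $x$ in $T\cup\ov{W_1\cup W_2}\cup\{x\}$. This circuit lies in $T_2\cup\ov{W_2}$, so it avoids $T_2$. Hence $(T_1\sm W_2)\cup\ov{W_1}$ $N$-spans $\ov{W_1\cap W_2}$. The set $T_1\cap W_2$ is $N$-independent over the former set, and so also over the latter.
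\end{proof}

\begin{lem}\label{lem:dense}
If $(M,N)$ is loose, then there is an $M$-independent set $B$ such that $B\cup\ov V$ $N$-spans $E$ for every $\aleph_0$-wave $V$.
\end{lem}

\begin{proof}
Write $P^F=(M_F,N)$. By Zorn's lemma, choose a maximal set $S$ such that $P^F$ is unhindered for every finite $F\subseteq S$. In this proof $F,F',G,H$ denote finite subsets of $S$. Let $W_F$ be the largest wave of $P^F$, and let $T_F$ be a witness for it. The sets $W_F$ increase with $F$.

These sets cover $E$. Indeed, $f\in W_{\{f\}}$ for $f\in S$, and an element in no $W_F$ could be added to $S$ by Lemma~\ref{lem:unh}(a). Moreover, every $\aleph_0$-wave $V$ lies in some $W_F$. To see this, let $T$ witness $V$ in $(M_Y,N)$ with $Y$ finite, and choose $F$ with $Y\subseteq W_F$. Then $T_F\cup(T\sm W_F)$ witnesses that $W_F\cup V$ is a wave of $P^F$, so $V\subseteq W_F$.

Well-order the finite subsets of $S$ by $<$, and put
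\[
B=\bigcup_F\Bigl(T_F\sm\bigcup_{F'<F}W_{F'}\Bigr).
\]
Each finite subset of $B$ lies in a set $\bigcup_{i\le n}(T_{F_i}\sm\bigcup_{j<i}W_{F_j})$ with $F_0<\dots<F_n$. By Lemma~\ref{lem:union}, that set is a witness in the unhindered pair $P^{F_0\cup\dots\cup F_n}$. Hence $B$ is $M$-independent.

It remains to fix $W=W_G$ and show that $B\cup\ov W$ $N$-spans $E$. First we check that
\begin{equation}\label{eq:same}
M_H\res W=M_G\res W\qquad\text{for all }H\supseteq G.
\end{equation}
The set $T_G$ is a witness in $P^H$, so it is $M$-independent over $H$. By \eqref{eq:sym}, $r_M(H\mid G\cup T_G)=r_M(H\mid G)$. Since $G\cup T_G$ $M$-spans $W$, we get $r_M(H\mid G\cup W)=r_M(H\mid G)$. A second use of \eqref{eq:sym} gives $r_M(A\mid H)=r_M(A\mid G)$ for finite $A\subseteq W$, which is \eqref{eq:same}.

For any $F$, Lemma~\ref{lem:unh}(b) shows that $T_F\cap W$ witnesses $W_F\cap W$ in $P^{F\cup G}$. By \eqref{eq:same}, it does so in $P^G$ too. Lemma~\ref{lem:union}, applied to these waves in the order $<$, shows that $B\cap W$ witnesses $W$ in $P^G$. Since $P^G$ is unhindered, $B\cup\ov W$ $N$-spans $E$.
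\end{proof}

As in \cite{J1}, we write $\cond(P)$ if $P[W]$ is solvable for every wave $W$ of $P$. This holds for loose pairs. It also holds for solvable pairs, because $J\cap W$ solves $P[W]$ whenever $J$ solves $P$.

\begin{lem}\label{lem:countable}
Suppose that $\cond(P)$ holds.
\begin{enumerate}
\item[(a)] For each $e\in E$ there is a finite $M$-independent set $I$ such that $e\in\cl_N(I)$ and $\cond(P/I)$ holds.
\item[(b)] There is an $\aleph_0$-operator $h$ such that $P\res X$ is solvable for every countable $h$-closed set $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $W$ be the largest wave, and let $J_0$ solve $P[W]$. Choose a finite $Y\subseteq\ov W$ with $e\in\cl_N(J_0\cup Y)$. In the loose pair $P\ominus W$, take $B$ from Lemma~\ref{lem:dense}. Then use Proposition~\ref{prop:aug} to get a set $J_1$ that is $M$-independent over $W$ and $N$-spans $B\cup Y$. The set $J=J_0\cup J_1$ is $M$-independent and $N$-spans $e$.

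Let $V$ be an $\aleph_0$-wave of $P$. Then $V\sm W$ is an $\aleph_0$-wave of $P\ominus W$, as one sees by removing $W$ from a witness. So $J_1\cup\ov V$ $N$-spans $\ov W$, and hence $J\cup\ov V$ $N$-spans $E$.

Choose a finite $I\subseteq J$ that $N$-spans $e$. Every wave $V$ of $P/I$ is an $\aleph_0$-wave of $P$. Therefore $J\cap V$ solves $(P/I)[V]=((M/I)\res V,N/\ov V)$.

(b) Call a finite $M$-independent set $I$ \emph{feasible} if $\cond(P/I)$ holds. The empty set is feasible. For each feasible $I$ and each $e$, part (a) applied to $P/I$ lets us choose a feasible $I^e\supseteq I$ that $N$-spans $e$. Let $h(F)$ be the union of the sets $I^e$ over all feasible $I\subseteq F$ and all $e\in F$. If $X=\{e_0,e_1,\dots\}$ is $h$-closed, put $I_0=\emptyset$ and $I_{n+1}=I_n^{e_n}$. Then $\bigcup_n I_n$ solves $P\res X$.
\end{proof}

\begin{prop}\label{prop:base}
$\R(\aleph_1)$ holds.
\end{prop}

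\begin{proof}
Let $P$ be unobstructed and let $g$ be an $\aleph_1$-operator. We define a decreasing sequence $(E_\xi)$, starting with $E_0=E$ and taking intersections at limits. Suppose that $E_\xi\ne\emptyset$. If $E_\xi$ is not a wave, let $E_{\xi+1}$ be the largest wave of $P[E_\xi]$. If it is a wave, then $P[E_\xi]$ has a nonempty cowave, and we remove this cowave to obtain $E_{\xi+1}$.

The nonempty sets $Z_\xi=E_\xi\sm E_{\xi+1}$ partition $E$. The pair
\[
Q_\xi=P[E_\xi]\ominus E_{\xi+1}=\bigl((M/E_{\xi+1})\res Z_\xi,\ (N/\ov{E_\xi})\res Z_\xi\bigr)
\]
is loose or solvable. So Lemma~\ref{lem:countable}(b) supplies an operator $h_\xi$ for it. Closing off in $\omega$ steps, we find a countable $g$-closed set $X$ such that, for every $\xi$ with $X\cap Z_\xi\ne\emptyset$:
\begin{itemize}
\item $X\cap Z_\xi$ is $h_\xi$-closed;
\item if $A+e\subseteq X\cap Z_\xi$ is finite and $e\in\cl_N(A\cup\ov{E_\xi})$, then $e\in\cl_N(A\cup(X\sm E_\xi))$.
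\end{itemize}
For these $\xi$ let $J_\xi$ solve $Q_\xi\res(X\cap Z_\xi)$, and put $J=\bigcup_\xi J_\xi$.

Each $J_\xi$ is $M$-independent over $E_{\xi+1}$, which contains all later $J_\eta$. So $J$ contains no $M$-circuit, as one sees by considering the first $J_\xi$ that a circuit would meet. By induction on $\xi$ and the second closure condition, $J$ $N$-spans each $X\cap Z_\xi$. Thus $J$ solves $P\res X$.
\end{proof}

\section{Contracting small sets}

In this section $\kappa$ is a regular uncountable cardinal for which $\R(\kappa)$ holds.

For matroids $N,N'$ on $E$, write $N'\preceq N$ if $\cl_N(A)\subseteq\cl_{N'}(A)$ for all $A$. It is enough to check finite $A$. If $N'\preceq N$, then every set that is $N'$-independent over $Y$ is $N$-independent over $Y$.

For a pair $P=(M,N)$ and a finite set $F$, put
\[
\rho(F)=\max\{r_N(F\mid\ov W): W\text{ is a $\kappa$-wave of }P\}.
\]
The $\kappa$-waves are directed under inclusion, and $r_N(F\mid\ov W)$ increases with $W$. So on the subsets of any fixed finite set, $\rho$ agrees with the rank function of $N_{\ov W}$ for all sufficiently large $\kappa$-waves $W$. It follows that $\rho$ is the rank function of a finitary matroid $\Lambda(P)$, and that
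\begin{equation}\label{eq:local}
N_{\ov W}\preceq\Lambda(P)\preceq N\qquad\text{for every $\kappa$-wave }W.
\end{equation}
Call $P$ \emph{local} if $\Lambda(P)=N$.

\begin{lem}\label{lem:local}
If $P=(M,N)$ is local and has no nonempty cowave, then $E$ is a wave.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:union}, it suffices to find a wave containing a given element $e$. For each finite $F$, locality gives a $\kappa$-wave $W_F\supseteq F$ with $r_N(F\mid\ov{W_F})=r_N(F)$. Let $T_F$ witness $W_F$ in $(M_{S_F},N)$, where $|S_F|<\kappa$. Let $t_F$ be the operator of Lemma~\ref{lem:skew} for $T_F$ over $\ov{W_F}$ in $N$. Define a $\kappa$-operator by
\[
g(F)=\{e\}\cup S_F\cup\bigcup_{F',F''\subseteq F}t_{F'}(F'').
\]
The pair $P^{\rm op}$ is loose, so we may apply $\R(\kappa)$ to it. We obtain a $g$-closed set $X$ and an $N$-independent set $T'\subseteq X$ that $M$-spans $X$.

Let $F\subseteq X$ be finite. Then $X$ is $t_F$-closed, so $T_F\sm X$ is $N$-independent over $X\cup\ov{W_F}$. Also $S_F\subseteq X$, so $T_F\cup X$ $M$-spans $W_F$. Thus $W_F\sm X$ is a wave of $P/X$.

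Let $W$ be the union of the sets $W_F$ over all finite $F\subseteq X$. Then $e\in X\subseteq W$, and $W\sm X$ is a wave of $P/X$ by Lemma~\ref{lem:union}. Let $T$ be a witness for it. Then $T'\cup T$ $M$-spans $W$. Every finite $F\subseteq T'$ is $N$-independent over $\ov{W_F}\supseteq\ov W$, so $T'$ is $N$-independent over $\ov W$. Finally, $T$ is $N$-independent over $X\cup\ov W$. Hence $T'\cup T$ witnesses that $W$ is a wave of $P$.
\end{proof}

\begin{prop}\label{prop:contract}
Assume $\R(\kappa)$, and let $P=(M,N)$ be unobstructed. There is an $\aleph_0$-operator $h$ such that $P/X$ is unobstructed for every $h$-closed set $X$ with $|X|<\kappa$.
\end{prop}

\begin{proof}
We describe a transfinite process that removes every element of $E$. We then show that it could not remove any element of an obstruction of $P/X$.

\emph{Step 1: the process.}
We define decreasing sets $E_\xi$ and $\preceq$-decreasing finitary matroids $N_\xi$ on $E$, such that all elements of $\ov{E_\xi}$ are loops of $N_\xi$. Write $P_\xi=(M,N_\xi)\res E_\xi$. Start with $E_0=E$ and $N_0=N$. There are two kinds of successor step.
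\begin{enumerate}
\item[(I)] If $P_\xi$ has a nonempty cowave $Z_\xi$, put $E_{\xi+1}=E_\xi\sm Z_\xi$ and $N_{\xi+1}=(N_\xi)_{Z_\xi}$. Fix a witness $J_\xi\subseteq Z_\xi$. It $N_\xi$-spans $Z_\xi$ and is $M$-independent over $E_{\xi+1}$.
\item[(II)] If $P_\xi$ has no nonempty cowave and is not local, put $E_{\xi+1}=E_\xi$. Let $N_{\xi+1}$ be $\Lambda(P_\xi)$ with the elements of $\ov{E_\xi}$ added as loops.
\end{enumerate}
At a limit $\xi$, put $E_\xi=\bigcap_{\eta<\xi}E_\eta$ and $r_{N_\xi}(F)=\min_{\eta<\xi}r_{N_\eta}(F)$ for finite $F$. The ranks of the subsets of any finite set are eventually constant. So this defines a finitary matroid, and $\cl_{N_\xi}(A)=\bigcup_{\eta<\xi}\cl_{N_\eta}(A)$ for all $A$.

Each successor step strictly decreases $E_\xi$ or $N_\xi$. Hence the process stops at some $\theta$, where $P_\theta$ is local and has no nonempty cowave.

We claim that $E_\theta=\emptyset$. Since $N_\theta\preceq N$ and $\ov{E_\theta}$ consists of loops of $N_\theta$, we have
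\[
N_\theta\res E_\theta\preceq N/\ov{E_\theta}.
\]
So every wave of $P_\theta$ is a wave of $P$, and every cowave of $P[E_\theta]$ is a cowave of $P_\theta$. By Lemma~\ref{lem:local}, $E_\theta$ is therefore a wave of $P$, and $P[E_\theta]$ has no nonempty cowave. As $P$ is unobstructed, $E_\theta=\emptyset$.

\emph{Step 2: the operator.}
For each step $\xi$ of type (I), let $t_\xi$ be the operator of Lemma~\ref{lem:skew} for $J_\xi$ over $E_{\xi+1}$ in $M$. Since $J_\xi\subseteq E_\xi$, we may take $t_\xi(F)=\emptyset$ whenever $r_M(F\mid E_{\xi+1})=r_M(F\mid E_\xi)$. For fixed finite $F$, the sequence $r_M(F\mid E_\xi)$ is nondecreasing and bounded by $|F|$. Therefore
\[
h(F)=\bigcup_\xi t_\xi(F)
\]
is finite. Let $X$ be $h$-closed with $|X|<\kappa$. By Lemma~\ref{lem:skew}, at every step of type (I),
\begin{equation}\label{eq:J}
J_\xi\sm X\text{ is $M$-independent over }E_{\xi+1}\cup X.
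\end{equation}

\emph{Step 3: an obstruction would survive.}
Suppose that $O\subseteq\ov X$ is an obstruction of $P/X$, and let $T$ witness that it is a wave. Complements are still taken in $E$. Then $T$ is $N$-independent over $\ov O$, and $r_M(O\mid T)\le|X|<\kappa$. Also, the pair
\[
Q=(P/X)[O]=\bigl((M/X)\res O,\ N/\ov O\bigr)
\]
has no nonempty cowave. We prove by induction on $\xi\le\theta$ that
\begin{equation}\label{eq:survive}
O\subseteq E_\xi\quad\text{and}\quad\cl_{N_\xi}(A)\subseteq\cl_N(A\cup\ov O)\ \text{ for all }A\subseteq E.
\end{equation}
This is clear at $0$ and at limits. Assume it for $\xi$.

Suppose that step $\xi$ is of type (I). By \eqref{eq:survive}, $J_\xi\cap O$ spans $Z_\xi\cap O$ in $N/\ov O$. By \eqref{eq:J}, it is $M$-independent over $(O\sm Z_\xi)\cup X$. So $Z_\xi\cap O$ is a cowave of $Q$, and hence is empty. Thus $O\subseteq E_{\xi+1}$, and
\[
\cl_{N_{\xi+1}}(A)=\cl_{N_\xi}(A\cup Z_\xi)\subseteq\cl_N(A\cup\ov O).
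\]

Suppose that step $\xi$ is of type (II). By \eqref{eq:survive}, $T$ is $N_\xi$-independent over $\ov O$. So $O$ is a $\kappa$-wave of $P_\xi$. By \eqref{eq:local},
\[
\cl_{N_{\xi+1}}(A)\subseteq\cl_{N_\xi}(A\cup\ov O)\subseteq\cl_N(A\cup\ov O).
\]

This proves \eqref{eq:survive}. It gives $O\subseteq E_\theta=\emptyset$, a contradiction.
\end{proof}

\section{The induction on cardinals}

For a fixed pair $P$, write $X\sqsubseteq X'$ if $X\subseteq X'$ and $(P\res X')/X$ is solvable. We use two facts.

\smallskip\noindent
\textbf{Chains.} Let $(X_\alpha)$ be a continuous increasing sequence such that $P\res X_0$ is solvable and $X_\alpha\sqsubseteq X_{\alpha+1}$ for all $\alpha$. Then $P\res\bigcup_\alpha X_\alpha$ is solvable. Indeed, the union of solutions of the successive pieces is a solution, by induction and because $M$ is finitary.

\smallskip\noindent
\textbf{Extension.} Let $\mu$ be infinite and assume $\R(\mu^+)$. Suppose that $P/X$ is unobstructed and $|X|,|Y|\le\mu$. Then there is $X'\supseteq Y$ such that $|X'|\le\mu$, $X\sqsubseteq X'$ and $P/X'$ is unobstructed. To see this, take $h$ from Proposition~\ref{prop:contract} for $P/X$ and $\mu^+$. Apply $\R(\mu^+)$ to $P/X$ and the operator $F\mapsto h(F)\cup(Y\sm X)$, and add the resulting set to $X$.

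\begin{prop}\label{prop:R}
$\R(\kappa)$ holds for every regular uncountable cardinal $\kappa$.
\end{prop}

\begin{proof}
We use induction on $\kappa$. By Proposition~\ref{prop:base}, we may assume that $\kappa>\aleph_1$. Let $P$ be unobstructed and let $g$ be a $\kappa$-operator.

\emph{Case 1: $\kappa$ is a limit cardinal.}
Using Extension, build $\emptyset=X_0\sqsubseteq X_1\sqsubseteq\cdots$ such that $|X_n|<\kappa$, $P/X_n$ is unobstructed, and $g(F)\subseteq X_{n+1}$ for all finite $F\subseteq X_n$. The size bounds hold because $\kappa$ is regular. Then $\bigcup_{n<\omega}X_n$ is as required.

\emph{Case 2: $\kappa=\nu^+$ with $\nu$ regular and uncountable.}
Take $h$ from Proposition~\ref{prop:contract} for $P$ and $\nu$. Write each $g(F)$ as an increasing union $\bigcup_{\alpha<\nu}g_\alpha(F)$ of sets of size less than $\nu$. We build a continuous increasing sequence $(X_\alpha)_{\alpha<\nu}$ of sets of size less than $\nu$, where $X_0=\emptyset$ and all later terms are $h$-closed.

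Given $X_\alpha$, the pair $P/X_\alpha$ is unobstructed. Apply $\R(\nu)$ to it and to the $\nu$-operator
\[
F\longmapsto\bigcup_{F'\subseteq X_\alpha\text{ finite}}\bigl(h(F\cup F')\cup g_\alpha(F')\bigr)\sm X_\alpha.
\]
Add the resulting set to $X_\alpha$ to obtain $X_{\alpha+1}$. Then $X_{\alpha+1}$ is $h$-closed and $X_\alpha\sqsubseteq X_{\alpha+1}$. Unions at limit stages are $h$-closed as well. The set $X=\bigcup_{\alpha<\nu}X_\alpha$ is $g$-closed and has size at most $\nu$, and $P\res X$ is solvable.

\emph{Case 3: $\kappa=\lambda^+$ with $\lambda$ singular.}
Let $\tau=\operatorname{cf}\lambda$. Choose a continuous increasing sequence $(\mu_i)_{i<\tau}$ of cardinals below $\lambda$, with supremum $\lambda$ and $\mu_0\ge\tau$. Write each $g(F)$ as an increasing union $\bigcup_{i<\tau}g_i(F)$ with $|g_i(F)|\le\mu_i$.

By recursion on $n<\omega$, simultaneously for all $i<\tau$, we construct sets $B_i^n\subseteq X_i^n$, both increasing in $n$. We require that $|X_i^n|\le\mu_i$, that $P/X_i^n$ is unobstructed, and that $B_i^n$ is a base of $M\res X_i^n$ which $N$-spans $X_i^n$. Start with empty sets.

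Given stage $n$, fix injections $\varphi_j^n\colon X_j^n\to\mu_j$ for $j<\tau$. By Extension, choose $X_i^{n+1}\sqsupseteq X_i^n$ of size at most $\mu_i$, with $P/X_i^{n+1}$ unobstructed, so that it contains:
\begin{enumerate}
\item[(a)] every $x\in X_j^n$ with $\varphi_j^n(x)<\mu_i$, for every $j<\tau$;
\item[(b)] the set $g_i(F)$, for every finite $F\subseteq X_i^n$;
\item[(c)] for every $x\in X_i^n\cap X_{i+1}^n$, a finite subset of $B_{i+1}^n$ that $M$-spans $x$.
\end{enumerate}
These demands involve at most $\mu_i$ elements. Extend a solution of $(P\res X_i^{n+1})/X_i^n$ to a base of $(M\res X_i^{n+1})/X_i^n$, and add this base to $B_i^n$ to obtain $B_i^{n+1}$.

Put $X_i=\bigcup_nX_i^n$ and $B_i=\bigcup_nB_i^n$. Then $B_i$ solves $P\res X_i$. By (a), the sequence $(X_i)_{i<\tau}$ is increasing. It is also continuous: if $j$ is a limit and $x\in X_j^n$, then $\varphi_j^n(x)<\mu_i$ for some $i<j$, and so $x\in X_i$.

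By (c), $B_{i+1}\cap X_i$ $M$-spans $X_i$. Hence $B_{i+1}\sm X_i$ is $M$-independent over $X_i$, and it solves $(P\res X_{i+1})/X_i$. Thus $X_i\sqsubseteq X_{i+1}$, and $P\res X$ is solvable for $X=\bigcup_iX_i$. Finally, $|X|\le\lambda$, and $X$ is $g$-closed by (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solv}]
Take a regular uncountable $\kappa>|E|$, and apply $\R(\kappa)$ to the operator with constant value $E$.
\end{proof}

\begin{thm}\label{thm:fin}
Any two finitary matroids $M,N$ on a common ground set have the intersection property.
\end{thm}

\begin{proof}
Let $W$ be the largest wave of $P=(M,N)$, and let $T$ be an $M$-independent witness. The pair $P\ominus W$ is loose, so it is solvable by Theorem~\ref{thm:solv}. Hence some base $J$ of $N\res\ov W$ is $M$-independent over $W$. Then $T\cup J$ is independent in both matroids, and it is optimal with the partition $E=W\sqcup\ov W$.
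\end{proof}

\section{Beyond finitary matroids}\label{sec:ext}

Matroids are no longer assumed to be finitary. The first reduction is due to Jo\'o \cite[Proposition 5.5]{J1}; we include a proof.

\begin{lem}\label{lem:nearly}
Any two nearly finitary matroids $M,N$ on a common ground set have the intersection property.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:fin}, there is an optimal set $I$ for $M^{\rm fin}$ and $N^{\rm fin}$, with partition $E=W\sqcup Z$. Deleting finitely many elements of $I$ gives a common independent set $I_0$ of $M$ and $N$.

Let $J$ be any common independent set of $M$ and $N$ with $J\sd I$ finite. It is also independent in both finitarizations. Compare $J\cap W$ with the base $I\cap W$ of $M^{\rm fin}\res W$, and $J\cap Z$ with the base $I\cap Z$ of $N^{\rm fin}\res Z$. This gives $|J\sm I|-|I\sm J|\le0$. Each application of Lemma~\ref{lem:edmonds} increases this difference by one. Starting from $I_0$, we therefore reach an optimal set after finitely many augmentations.
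\end{proof}

For the last step we use the duality translation of Bowler and Carmesin \cite{BC}, followed by a subdivision that separates the finitary parts from the cofinitary parts.

Let $K$ be a matroid on a set $D$, and let $I,W\subseteq D$. Say that $(I,W)$ \emph{fits} $K$ if $I\cap W$ spans $W$ and $I\sm W$ is independent over $W$. In a direct sum this can be checked in each summand separately. A set is spanning if and only if its complement is independent in the dual. Applying this to $K\res W$ and $K/W$, we see that $(I,W)$ fits $K$ if and only if $(D\sm I,D\sm W)$ fits $K^*$. Consequently:
\begin{quote}
$(*)$ Matroids $M,N$ on $E$ have the intersection property if and only if there are $I,W\subseteq E$ such that $(I,W)$ fits $M$ and $(\ov I,W)$ fits $N^*$.
\end{quote}
Indeed, the second requirement says that $(I,\ov W)$ fits $N$. An optimal set with its partition satisfies both requirements. Conversely, if both hold, take an $M$-base of $W$ inside $I\cap W$ and an $N$-base of $\ov W$ inside $I\sm W$. Their union is optimal.

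\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M,N\in\mathcal C$, and form $K=M\oplus N^*$ on two disjoint copies of $E$. Call the two copies of an element \emph{twins}. By $(*)$, we need a pair $(I,W)$ that fits $K$ and satisfies:
\begin{quote}
$(\dagger)$ of any two twins, $I$ contains exactly one, and $W$ contains both or neither.
\end{quote}
The direct sum of two nearly finitary matroids is nearly finitary. So $K=K_0\oplus K_1$, with $K_0$ nearly finitary and $K_1$ nearly cofinitary.

Whenever two twins $a,b$ lie in the same $K_i$, add to $K_{1-i}$ a new direct summand consisting of a two-element circuit $\{a',b'\}$. Replace the twin pair $\{a,b\}$ by the twin pairs $\{a,a'\}$ and $\{b,b'\}$. Any direct sum of two-element circuits is both finitary and cofinitary. Hence the resulting matroids $K_0'$ and $K_1'$ are still nearly finitary and nearly cofinitary, respectively.

The new twin relation is a bijection between the ground sets of $K_0'$ and $K_1'$. Identify these sets along it, and apply Lemma~\ref{lem:nearly} and $(*)$ to $K_0'$ and $(K_1')^*$. We obtain $(I,W)$ that fits $K_0'\oplus K_1'$ and satisfies $(\dagger)$ for the new twins. Its trace on the ground set of $K$ fits $K$. We adjust this trace at each replaced pair $\{a,b\}$ as follows.
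\begin{itemize}
\item Suppose that $a,b\in W$. Then $a',b'\in W$, so $I$ contains at least one of $a',b'$, and hence at most one of $a,b$. If it contains neither, add $a$ to $I$.
\item Suppose that $a,b\notin W$. Then $I$ contains at most one of $a',b'$, and hence at least one of $a,b$. If it contains both, remove $a$ from $I$.
\item Suppose that exactly one of them is in $W$, say $a$. Then $a'\in W$ and $b'\notin W$, which forces $a'\in I$ and $b'\notin I$. So $a\notin I$ and $b\in I$. Remove $a$ from $W$.
\end{itemize}
Make all these changes simultaneously. The set $I\cap W$ can only grow, while $W$ and $I\sm W$ can only shrink. So the adjusted pair still fits $K$, and it satisfies $(\dagger)$ for the original twins.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pc}]
We use the reduction from \cite{BC}. On $E\times\Theta$, let $M$ be the direct sum of copies of the $M_i$ on the sets $E\times\{i\}$. Let $N$ be the direct sum of the uniform matroids of rank one on the sets $\{e\}\times\Theta$. Both belong to $\mathcal C$, so there is an optimal set $I$ with a partition $E\times\Theta=W\sqcup Z$. Put
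\[
S_i=\{e:(e,i)\in I\cap W\},\qquad I_i=\{e:(e,i)\in I\cap Z\},
\]
and let $E_c=\bigcup_iI_i$ and $E_p=E\sm E_c$.

Since $I$ is $N$-independent, the $S_i$ are pairwise disjoint subsets of $E_p$. Since $I\cap Z$ $N$-spans $Z$, we have $E_p\times\Theta\subseteq W$. So $S_i$ spans $E_p$ in $M_i$. Finally, $S_i\cup I_i$ is $M_i$-independent, so $I_i$ is independent in $M_i/E_p$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
The deduction is as in \cite{AZ,J1}. If $B$ is an $M$-independent base of $N$, then $B\cap W$ contains a base of $N/\ov W$ for every $W$. So the condition is necessary.

Conversely, assume the condition, and let $I$ be optimal with partition $E=W\sqcup Z$. Then $I\cap W$ is a base of $M\res W$ that is independent in $N/Z$. Hence $N/Z$ has an $M$-independent base $J$. The set $I\cap Z$ is a base of $N\res Z$ and is $M$-independent over $W$. Therefore $J\cup(I\cap Z)$ is an $M$-independent base of $N$.
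\end{proof}

\end{document}
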